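\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,natbib,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\subsec}[1]{\par\medskip\noindent\textbf{#1. }}
\newcommand{\Frame}{\par\medskip\hrule height 0.8pt\medskip}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\SUBEXP}{\mathsf{SUBEXP}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Almost Logarithmic Hardness of Multicut\\and Multidimensional Graph Partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\varepsilon>0$, Minimum Multicut in undirected graphs cannot be approximated within a factor of $(\log n)^{1-\varepsilon}$, even in quasi-polynomial time, unless $\NP$ has subexponential-time algorithms. In this problem, one has to delete as few edges as possible so that every pair of vertices from a given list becomes disconnected. Thus, under the Exponential Time Hypothesis, the exponent in the $O(\log n)$ approximation of \citet*{GVY} is optimal, and Multicut is strictly harder to approximate than Sparsest Cut.

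The same lower bound holds for Correlation Clustering on general weighted graphs. It also holds for graph partitioning with $d$-dimensional weights, where $d$ is part of the input, even if there are $n$ identical bins and the algorithm may exceed all capacities by an arbitrary constant factor.
\end{abstract}

\section{Introduction}

We consider two problems in which a graph has to be cut into many pieces. In \emph{Minimum Multicut}, the input is an undirected graph $G=(V,E)$ on $n$ vertices and a list of demand pairs. A solution is a partition of $V$ that separates every demand pair, and its cost is the number of edges between different pieces. The second problem was introduced by \citet{MM}. It extends the nonuniform partitioning problem of \citet{KNST}, and models the placement of communicating tasks on machines that have several limited resources.

\begin{definition}[Graph partitioning with $d$-dimensional weights]
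The input consists of a graph $G=(V,E)$, weights $r_j(u,i)\ge 0$ and capacities $c_j(i)\ge 0$, where $u\in V$, $i\in[k]$ and $j\in[d]$. A partition $P_1,\dots,P_k$ of $V$, possibly with empty pieces, has \emph{violation} at most $\kappa$ if $\sum_{u\in P_i}r_j(u,i)\le\kappa\, c_j(i)$ for all $i$ and $j$. The optimum $OPT$ is the least number of edges cut by a partition with violation at most $1$.
\end{definition}

Multicut is a special case: take $n$ bins, and for every demand pair create a resource of capacity $1$ of which each of the two vertices uses one unit.

The classical guarantee for problems of this kind is $O(\log n)$. It was obtained by \citet{LR} for Sparsest Cut and by \citet*{GVY} for Multicut. Starting with the work of \citet*{ARV}, semidefinite programming reduced it to roughly $\sqrt{\log n}$ for many problems with two pieces \citep{ACMM,ALN}. For problems with $k$ pieces, it gave the ratio $O(\sqrt{\log n\log k})$ \citep{KNS}. In particular, \citet{MM} achieve this ratio for $d$-dimensional weights, with violation $5d(1+\varepsilon)$. However, when $k$ is polynomial in $n$, the ratio is again $O(\log n)$. For Multicut, the $O(\log n)$ bound has stood for over thirty years, and \citet{ACMM} showed that the natural semidefinite relaxation has integrality gap $\Omega(\log n)$. Is the logarithm a weakness of these relaxations, or is it inherent in cutting a graph into many pieces?

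Known hardness results are far from answering this question. Multicut is APX-hard \citep{DJPSY}. \citet{CKKRS} showed that the Unique Games Conjecture rules out every constant factor, and that a quantitatively stronger conjecture gives a lower bound of $\Omega(\sqrt{\log\log n})$; see also \citet{KV}. A proof of the conjecture was recently announced by \citet{OAIa}. Much larger lower bounds are known for directed graphs \citep{CK}, but they do not apply to undirected ones.

We show that the logarithm is inherent, up to an arbitrarily small loss in the exponent. Let $\SUBEXP=\bigcap_{\zeta>0}\mathsf{DTIME}(2^{s^\zeta})$, where $s$ is the input size. Our assumption is that $\NP\not\subseteq\SUBEXP$, which follows from the Exponential Time Hypothesis.

\begin{theorem}\label{thm:multicut}
Suppose that $\NP\not\subseteq\SUBEXP$, and let $\varepsilon\in(0,1)$. No quasi-polynomial-time algorithm approximates Minimum Multicut within a factor of $(\log n)^{1-\varepsilon}$, even on simple unweighted undirected graphs. The same bound holds for minimizing disagreements in Correlation Clustering on general weighted graphs.
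\end{theorem}

Allowing violation $2$ makes the above encoding of Multicut trivial. Nevertheless, no constant violation removes the logarithm.

\begin{theorem}\label{thm:multi-dim}
Suppose that $\NP\not\subseteq\SUBEXP$, and let $\varepsilon\in(0,1)$ and $\kappa\ge1$. No quasi-polynomial-time algorithm for graph partitioning with $d$-dimensional weights always finds a partition with violation at most $\kappa$ and cost at most $(\log n)^{1-\varepsilon}\,OPT$. This holds even if $k=n$, $d\le n^{\kappa+1}$, all capacities equal $1$, and the weights lie in $\{0,1\}$ and do not depend on the bin.
\end{theorem}

With $n$ bins, a feasible solution is trivial to find, so the hardness is not caused by bin packing. These instances also have an $O(\log n)$ approximation with violation $2$ (Remark~\ref{rem:upper}). Hence the exponent is optimal in both theorems. Theorem~\ref{thm:multi-dim} makes no claim about constant $d$, or about violation proportional to $d$. Our reductions are deterministic, so both theorems extend to randomized algorithms if $\mathsf{DTIME}$ is replaced with $\mathsf{BPTIME}$ in the assumption.

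The proof does not use Unique Games. The only hardness result we rely on is the theorem of \citet{KS} on Bipartite Expansion, which builds on the quasi-random PCP of \citet{Khot}. In that problem, one has to distinguish bipartite graphs in which some set of measure $\alpha$ has a neighborhood of small measure $\beta$ from graphs in which even smaller sets are adjacent to almost everything.

We proceed in two steps. First, we reduce Bipartite Expansion to Multicut (Section~\ref{sec:reduction}). The resulting gap is about $1/\beta$, while $\log n$ is about $1/\alpha$. This is not yet enough, because the theorem of Khot and Saket allows $\alpha$ to be far smaller than $\beta$. So, second, we amplify their instances until $\beta\le\alpha^{1-2\eta}$ for an arbitrarily small $\eta>0$ (Appendix~\ref{sec:amplify}). The gap is then almost $\log n$.

Several ingredients have precedents. \citet{RS} also label a long tuple by the positions at which it meets a hidden small set. The constant-parameter gap that we obtain in Lemma~\ref{lem:or} is similar to the biclique gap that \citet{Man} derived from the Small Set Expansion Hypothesis. Our proof of that lemma is a sharp threshold argument in the style of Margulis and Russo. The proof of Lemma~\ref{lem:and} uses the induction method of \citet{Tal}. Conjunctions and sums of rare events also appear in the constant-factor hardness proof for Uniform Sparsest Cut by \citet{OAIb}.

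\section{Reduction}\label{sec:reduction}

\subsec{Bipartite Expansion}
We write $B=(Z,X)$ for a bipartite graph with sides $Z$ and $X$. We denote adjacency by $z\sim x$, and the set of neighbors of a set $S$ by $N(S)$. The letter $\mu$ stands for the uniform probability measure on the finite set under discussion.

\begin{definition}
An \emph{$(\alpha,\beta)$-witness} in $B=(Z,X)$ is a set $S\subseteq Z$ with $\mu(S)\ge\alpha$ and $\mu(N(S))\le\beta$. The graph $B$ is an \emph{$(\alpha,\delta)$-disperser} if $\mu(N(A))\ge1-\delta$ for every $A\subseteq Z$ with $\mu(A)\ge\alpha$.
\end{definition}

We start from the following reduction.

\begin{theorem}[\citet{KS}]\label{thm:KS}
For all constants $\tau,\gamma,\sigma\in(0,1)$, there are a constant $\alpha_0\in(0,1)$ and a deterministic algorithm that maps a SAT formula of size $s$, in time $2^{O(s^\sigma)}$, to a bipartite graph $B$ with the following properties.
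\begin{itemize}
\item If the formula is satisfiable, then $B$ has an $(\alpha_0,\gamma)$-witness.
\item If the formula is unsatisfiable, then $B$ is a $(\tau\alpha_0,\gamma)$-disperser.
\end{itemize}
\end{theorem}

In Appendix~\ref{sec:amplify}, we deduce a version in which the witness can be made as small as we wish, and its neighborhood is not much larger than the witness itself.

\begin{theorem}\label{thm:amplified}
For all constants $\eta\in(0,1/2)$ and $\sigma\in(0,1)$, there are a constant $p\in(0,1/2)$ and a deterministic algorithm that maps a SAT formula of size $s$ and an integer $h\ge1$, in time $2^{O(hs^\sigma)}$, to a bipartite graph $B$ with the following properties, where $\alpha=p^h$.
\begin{itemize}
\item If the formula is satisfiable, then $B$ has an $(\alpha,\alpha^{1-2\eta})$-witness.
\item If the formula is unsatisfiable, then $B$ is an $(\alpha^2,\alpha^2)$-disperser.
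\end{itemize}
\end{theorem}

\subsec{Construction}
We first explain the idea. Consider the random walk on $X^t$ that resamples one entry at each step. Given an $(\alpha,\beta)$-witness $S$, group the tuples according to the positions of their entries from $N(S)$. A step changes the group with probability at most $2\beta$, no matter how large $t$ is. We would like to design demand pairs that allow this partition, but forbid every cheap partition when $B$ is a disperser.

To do so, we challenge a piece with a random list of somewhat more than $1/\alpha$ elements of $Z$. We ask it for a tuple that contains a neighbor of each element, in one of a few prescribed positions. A group defined by $S$ almost never has such a tuple. The list contains an element of $S$, and neighbors of this element occur only in a small fixed set of positions. In a disperser, on the other hand, every piece with a small boundary has such a tuple for most lists. We can walk inside the piece and collect the required neighbors one by one.

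It remains to charge a piece for the lists that it can answer. We make the list a part of the vertex and resample it at every step of the walk. Demand pairs force a piece to exclude the vertices that carry such lists, and the piece pays for all edges that lead to them.

Here is the formal description. We denote by $x^{j\leftarrow a}$ the tuple $x$ with its $j$-th entry replaced by $a$.

\Frame
\noindent\textbf{Reduction from Bipartite Expansion}

\smallskip
\noindent\textbf{Input:} a bipartite graph $B=(Z,X)$, a number $\alpha\in(0,10^{-3}]$, and an integer $L\ge2$.

\smallskip
\noindent\textbf{Output:} an edge-weighted undirected graph $G$ on a set $V$, and a symmetric conflict relation on $V$.

\begin{enumerate}
\item Let $m=\lceil\alpha^{-1}\ln(1/\alpha)\rceil$, $\ell=\lceil64\ln(1/\alpha)\rceil$ and $t=32Lm$.
\item A \emph{request} is a pair $(z,J)\in Z\times[t]^\ell$. A \emph{list} is an $m$-tuple of requests, and $Q$ is the set of all lists. A tuple $x\in X^t$ \emph{serves} the request $(z,J)$ if $z\sim x_j$ for some entry $j$ of $J$. It serves a list if it serves all requests in the list.
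\item Let $V=X^t\times Q$ and $n=|V|$.
\item A \emph{step} from $(x,q)$ picks $j\in[t]$, $a\in X$ and $q'\in Q$ uniformly and independently, and moves to $(x^{j\leftarrow a},q')$. Let $K$ be the transition matrix, which is symmetric. For $u\ne v$, give the edge $\{u,v\}$ weight $2K(u,v)/n$.
\item Distinct vertices $(x,q)$ and $(x',q')$ \emph{conflict} if $x$ serves $q'$ or $x'$ serves $q$.
\end{enumerate}
\Frame

The \emph{cost} of a partition of $V$ is the total weight of the edges between different pieces. It equals the probability that a step from a uniformly random vertex ends in a different piece. We record two consequences of the choice of parameters:
\begin{equation}\label{eq:params}
(31/32)^\ell\le\alpha^2,\qquad 2m\alpha^2\le1/16.
\end{equation}

\subsec{Analysis}
The next theorem summarizes the properties of the reduction. We combine it with Theorem~\ref{thm:amplified} in Appendix~\ref{sec:hardness}. For Multicut, only the case $L=2$ is needed.

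\begin{theorem}\label{thm:main}
The output of the reduction satisfies the following.
\begin{enumerate}
\item If $B$ has an $(\alpha,\beta)$-witness, then some partition of cost at most $2\alpha+2(\ell+1)\beta$ separates all conflicting pairs.
\item If $B$ is an $(\alpha^2,\alpha^2)$-disperser, then every partition of cost at most $1/2$ has a piece that contains $L$ pairwise conflicting vertices.
\end{enumerate}
\end{theorem}

We need two lemmas for the second part. Given a set $A\subseteq X^t$, we say that a position $j\in[t]$ is \emph{free} for $x\in A$ if $\mu\{a\in X:x^{j\leftarrow a}\in A\}\ge1/16$. We say that $A$ is \emph{flexible} if it is nonempty and every $x\in A$ has at least $t/16$ free positions. The first lemma finds a flexible set inside every cheap partition.

\begin{lemma}\label{lem:core}
Every partition of cost at most $1/2$ has a piece $P$ for which there is a flexible set $A\subseteq X^t$ such that
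$$\mu\{q\in Q:(x,q)\in P\}\ge1/8\qquad\text{for all }x\in A.$$
\end{lemma}

\begin{proof}
Write $K(u,C)=\sum_{v\in C}K(u,v)$ and $K(C,C)=\sum_{u\in C}K(u,C)$. The sum of $K(P,P)$ over all pieces is at least $n/2$. So some nonempty piece $P$ has $K(P,P)\ge|P|/2$. Let $C$ be a minimal nonempty subset of $P$ with $K(C,C)\ge|C|/2$.

We claim that $K(u,C)\ge1/4$ for every $u\in C$. If not, then by the symmetry of $K$, the set $C'=C\setminus\{u\}$ satisfies
$$K(C',C')\ge K(C,C)-2K(u,C)>|C'|/2.$$
The strict inequality shows that $C'$ is nonempty, which contradicts the minimality of $C$.

Let $f(x)=\mu\{q:(x,q)\in C\}$ and $A=\{x:f(x)\ge1/8\}$. For every $(x,q)\in C$,
$$\frac14\le K((x,q),C)=\Exp_{j,a}\,f(x^{j\leftarrow a})\le\frac18+\Pr_{j,a}(x^{j\leftarrow a}\in A).$$
Hence $A$ is nonempty, and $\Pr_{j,a}(x^{j\leftarrow a}\in A)\ge1/8$ for every $x\in A$. Positions that are not free contribute at most $1/16$ to this probability. Therefore, at least $t/16$ positions are free.
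\end{proof}

The second lemma shows that, in a disperser, a flexible set can serve most lists while keeping a given set of entries unchanged.

\begin{lemma}\label{lem:walk}
Suppose that $B$ is an $(\alpha^2,\alpha^2)$-disperser and that $A$ is flexible. Let $x\in A$, and let $F\subseteq[t]$ have size at most $t/32-m$. For at least a $15/16$ fraction of the lists $q$, there are $x'\in A$ and a set $F'\supseteq F$ of size $|F|+m$ such that $x'$ agrees with $x$ on $F$, and every tuple that agrees with $x'$ on $F'$ serves $q$.
\end{lemma}

\begin{proof}
We reveal the requests $(z_1,J_1),\dots,(z_m,J_m)$ of a random list in order. We maintain a tuple $y\in A$ and a set of frozen positions. Initially, $y=x$ and the frozen set is $F$.

At stage $i$, at most $t/32$ positions are frozen. So at least $t/32$ positions are free for $y$ and not frozen. Reveal $J_i$. By~(\ref{eq:params}), it contains such a position except with probability at most $\alpha^2$. Let $j$ be the first one, and let $D=\{a:y^{j\leftarrow a}\in A\}$. Then $\mu(D)\ge1/16>\alpha^2$.

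The set of vertices of $Z$ that have no neighbor in $D$ has measure less than $\alpha^2$. Otherwise, its neighborhood would have measure at least $1-\alpha^2$ and would meet $D$. Now reveal $z_i$, which is uniform and independent of $D$. Except with probability at most $\alpha^2$, it has a neighbor $a\in D$. We replace $y$ with $y^{j\leftarrow a}\in A$ and freeze $j$. Every tuple whose $j$-th entry is $a$ serves $(z_i,J_i)$.

All $m$ stages succeed with probability at least $1-2m\alpha^2\ge15/16$. In that case, we let $x'$ be the final tuple and $F'$ be the final frozen set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part 1.} Let $S$ be the witness, and let $I(x)=\{j:x_j\in N(S)\}$ for $x\in X^t$. Call a vertex $(x,q)$ \emph{good} if $q$ contains a request $(z,J)$ such that $z\in S$ and no entry of $J$ lies in $I(x)$. For every $I\subseteq[t]$, the good vertices with $I(x)=I$ form one piece. Every remaining vertex forms a piece by itself.

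Consider good vertices $(x,q)$ and $(x',q')$ with $I(x)=I(x')$. The list $q'$ contains a request $(z,J)$ such that $z\in S$ and $x_j\notin N(S)$ for all entries $j$ of $J$. So $x$ does not serve $q'$. Likewise, $x'$ does not serve $q$. Thus no piece contains a conflicting pair.

We now bound the cost. A random list has no request with $z\in S$ with probability at most $(1-\alpha)^m\le\alpha$. If it has one, fix the first such request $(z,J)$. Over the choice of $x$, some entry of $J$ lies in $I(x)$ with probability at most $\ell\beta$. Hence a random vertex fails to be good with probability at most $\alpha+\ell\beta$.

Both ends of a step from a uniformly random vertex are uniformly distributed. The step changes $I(x)$ only if the old or the new entry belongs to $N(S)$, and this has probability at most $2\beta$. So the cost is at most $2(\alpha+\ell\beta)+2\beta$.

\emph{Part 2.} Take $P$ and $A$ from Lemma~\ref{lem:core}. Choose any $x^1\in A$, and let $F_1=\varnothing$. For $i=1,\dots,L$, suppose that we have $x^i\in A$ and a set $F_i$ of size $(i-1)m\le t/32-m$. We choose a list $q^i$ such that
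\begin{itemize}
\item $(x^i,q^i)\in P$;
\item the conclusion of Lemma~\ref{lem:walk} holds for $x^i$, $F_i$ and $q^i$;
\item $q^i$ differs from $q^1,\dots,q^{i-1}$.
\end{itemize}
Since $|Q|\ge t\ge32L$, a random list has all three properties with probability at least $1/8-1/16-1/32>0$. Let $x^{i+1}$ and $F_{i+1}$ be the tuple and the set given by Lemma~\ref{lem:walk}.

The vertices $(x^1,q^1),\dots,(x^L,q^L)$ are distinct and belong to $P$. If $i<i'$, then $x^{i'}$ agrees with $x^{i+1}$ on $F_{i+1}$, and therefore serves $q^i$. So these vertices conflict pairwise.
\end{proof}

\appendix

\section{Amplification of Bipartite Expansion}\label{sec:amplify}

We prove Theorem~\ref{thm:amplified} by applying two product constructions. The first one brings the measures of the witness and of its neighborhood within an absolute constant factor of each other. The second one makes both measures small.

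\begin{lemma}\label{lem:or}
Let $p,\delta\in(0,1/2)$, $b=\lceil16/\delta^3\rceil$ and $\gamma=p\delta2^{-b}$. Let $0<\alpha\le p$ and $M=\lceil2p/\alpha\rceil$. Given $B=(Z,X)$ with $|Z|\ge1/\alpha$, define the bipartite graph
$$B'=(Z^M,\;Z^{2M}\times X^b),$$
in which $\mathbf z\sim(\mathbf w,\mathbf y)$ if every entry of $\mathbf z$ is an entry of $\mathbf w$ or is adjacent in $B$ to an entry of $\mathbf y$.
\begin{enumerate}
\item If $B$ has an $(\alpha,\gamma)$-witness, then $B'$ has a $(p,13p)$-witness.
\item If $B$ is a $(\gamma\alpha,\gamma)$-disperser, then $B'$ is a $(\delta,\delta)$-disperser.
\end{enumerate}
\end{lemma}

It is essential that $b$, and hence $\gamma$, does not depend on $\alpha$. In Theorem~\ref{thm:KS}, the measure of the witness is determined only after $\gamma$ has been chosen.

\begin{proof}
Note that $2p\le M\alpha\le3p$.

\emph{Part 1.} Since $|Z|\ge1/\alpha$, we can shrink the witness to a set $S$ with $\alpha\le\mu(S)\le2\alpha$. Let $S'\subseteq Z^M$ consist of the tuples that have an entry in $S$. Then $\mu(S')\ge1-e^{-2p}\ge p$. If $(\mathbf w,\mathbf y)\in N(S')$, then $\mathbf w$ has an entry in $S$ or $\mathbf y$ has an entry in $N(S)$. Hence $\mu(N(S'))\le4M\alpha+b\gamma\le13p$.

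\emph{Part 2.} Fix $A\subseteq Z^M$ with $\mu(A)\ge\delta$. We say that a pair of sets $W\subseteq Z$, $Y\subseteq X$ \emph{reaches} $A$ if some tuple in $A$ has all its entries in $W\cup N(Y)$. Let $w_1,\dots,w_{2M}\in Z$ and $y_1,\dots,y_b\in X$ be uniform and independent. Put $W_i=\{w_1,\dots,w_i\}$ and $Y_j=\{y_1,\dots,y_j\}$. We have to show that $(W_{2M},Y_b)$ reaches $A$ with probability at least $1-\delta$.

Let $\theta=2\gamma\alpha$, and define families of subsets of $Z$ by
$$\calF_0=\{W:(W,\varnothing)\text{ reaches }A\},\qquad
\calF_j=\big\{W:\mu\{z:W\cup\{z\}\in\calF_{j-1}\}\ge\theta\big\}.$$
By induction, every $\calF_j$ is closed under taking supersets. Since $\theta\le1$, it follows that $\calF_{j-1}\subseteq\calF_j$.

We first show that, for every $j\le b$ and every fixed $W\in\calF_j$,
\begin{equation}\label{eq:finish}
\Pr\big((W,Y_j)\text{ does not reach }A\big)\le(2^j-1)\gamma.
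\end{equation}
This is clear for $j=0$. For $j\ge1$, let $D=\{z:W\cup\{z\}\in\calF_{j-1}\}$, so that $\mu(D)\ge\theta$. Let $D'$ be the random set of those $z\in D$ for which $(W\cup\{z\},Y_{j-1})$ reaches $A$. By induction, $\Exp\,\mu(D\setminus D')\le(2^{j-1}-1)\gamma\,\mu(D)$. So, by Markov's inequality, $\mu(D')\ge\mu(D)/2\ge\gamma\alpha$ except with probability at most $(2^j-2)\gamma$.

Suppose that $\mu(D')\ge\gamma\alpha$. The vertex $y_j$ is independent of $D'$, and $B$ is a disperser. Hence, with probability at least $1-\gamma$, the vertex $y_j$ is adjacent to some $z\in D'$. Then $W\cup\{z\}\cup N(Y_{j-1})\subseteq W\cup N(Y_j)$, and so $(W,Y_j)$ reaches $A$. This proves~(\ref{eq:finish}).

Next, we show that
\begin{equation}\label{eq:near}
\Pr(W_{2M}\notin\calF_b)\le\delta/2.
\end{equation}
Let $g(W)$ be the number of indices $j\in\{0,\dots,b-1\}$ for which $W\notin\calF_j$. Adding elements to $W$ does not increase $g(W)$. Thus the numbers $e_i=\Exp\,g(W_i)$ form a non-increasing sequence in $[0,b]$.

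Adding one random element rarely decreases $g$ by more than $1$. Indeed, suppose that $g(W)=j\ge2$. Then $W\notin\calF_{j-1}$. So the set of $z$ with $W\cup\{z\}\in\calF_{j-2}$, which is the set of $z$ with $g(W\cup\{z\})\le j-2$, has measure less than $\theta$. Consequently, the difference $\Delta_i=g(W_{i-1})-g(W_i)$ lies in $\{0,1\}$ except with probability at most $\theta$, and
$$\Exp\,\Delta_i^2\le e_{i-1}-e_i+\theta b^2.$$

We now use the Efron--Stein inequality \citep[Theorem~3.1]{BLM}. It states that a function $\Phi$ of independent random variables satisfies $\Var\Phi\le\sum_a\Exp(\Phi-\Phi_a)^2$, where $\Phi_a$ is any function of all the variables but the $a$-th. We take $\Phi=g(W_i)$, and obtain $\Phi_a$ by omitting the sample $w_a$. By symmetry, for $i\le2M$,
$$\Var g(W_i)\le i\,\Exp\,\Delta_i^2\le2M(e_{i-1}-e_i+\theta b^2).$$
On the other hand, $(w_1,\dots,w_M)\in A$ with probability at least $\delta$, and in this case $g(W_i)=0$ for all $i\ge M$. Therefore, $\Var g(W_i)\ge\delta e_i^2\ge\delta e_{2M}^2$ for $M\le i\le2M$. Averaging over $i=M+1,\dots,2M$, we get
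$$\delta e_{2M}^2\le2(e_M-e_{2M})+2M\theta b^2\le4b.$$
In the last step, we used that $M\theta\le6p\gamma\le2^{-b}\le1/b$. It follows that $(e_{2M}/b)^2\le4/(\delta b)\le\delta^2/4$. If $W_{2M}\notin\calF_b$, then $g(W_{2M})=b$. So Markov's inequality gives~(\ref{eq:near}).

By (\ref{eq:finish}) and (\ref{eq:near}), the pair $(W_{2M},Y_b)$ fails to reach $A$ with probability at most $\delta/2+2^b\gamma\le\delta$.
\end{proof}

In the second construction, we take a power of the graph and tolerate a few non-adjacent coordinates. Without this tolerance, the disperser parameters need not improve with the power.

\begin{lemma}\label{lem:and}
Let $\alpha,\beta,\delta,\eta\in(0,1)$ and $h\ge1$. Given $B=(Z,X)$, define the bipartite graph $B_{h,\eta}=(Z^h,X^h)$, in which $\mathbf z\sim\mathbf x$ if $z_i\sim x_i$ for all but at most $\eta h$ indices $i$.
\begin{enumerate}
\item If $B$ has an $(\alpha,\beta)$-witness, then $B_{h,\eta}$ has an $\big(\alpha^h,\binom{h}{\lfloor\eta h\rfloor}\beta^{(1-\eta)h}\big)$-witness.
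\item If $B$ is a $(\delta,\delta)$-disperser, then $B_{h,\eta}$ is a $(\lambda,\lambda)$-disperser for every $\lambda\ge(3\delta^\eta)^{h/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ is a witness in $B$, then every neighbor of $S^h$ has at least $h-\lfloor\eta h\rfloor$ entries in $N(S)$. Part~1 follows by the union bound.

For Part~2, let $\dist(\mathbf x,A)=\min_{\mathbf z\in A}|\{i:z_i\not\sim x_i\}|$. We prove by induction on $h$ that every nonempty $A\subseteq Z^h$ satisfies
\begin{equation}\label{eq:moment}
\Exp_{\mathbf x\in X^h}\,\delta^{-\dist(\mathbf x,A)}\le3^h/\mu(A).
\end{equation}
The case $h=0$ is trivial. For $h\ge1$, let $A_z=\{\mathbf z'\in Z^{h-1}:(\mathbf z',z)\in A\}$ and $\nu=\max_z\mu(A_z)$. Note that $\nu\ge\mu(A)$. For $a\in X$, let $\phi(a)$ be the expectation in~(\ref{eq:moment}) conditioned on $x_h=a$.

If $A_z$ is nonempty, then $\dist((\mathbf x',a),A)\le\dist(\mathbf x',A_z)+1$, and the term $1$ can be dropped when $z\sim a$. So the induction hypothesis gives two bounds:
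$$\phi(a)\le\frac{3^{h-1}}{\delta\nu}\quad\text{for all }a,\qquad\qquad
\phi(a)\le\frac{3^{h-1}}{\mu(A_z)}\quad\text{if }z\sim a\text{ and }A_z\ne\varnothing.$$
If $\mu(A)\le2\delta\nu$, then the first bound implies~(\ref{eq:moment}). Otherwise, let $D=\{z:\mu(A_z)\ge\mu(A)/2\}$. Since $\mu(A)\le\mu(A)/2+\nu\mu(D)$, we have $\mu(D)\ge\mu(A)/(2\nu)>\delta$. Hence $\mu(N(D))\ge1-\delta$. We apply the second bound on $N(D)$ and the first bound elsewhere:
$$\Exp_a\,\phi(a)\le\frac{2\cdot3^{h-1}}{\mu(A)}+\delta\cdot\frac{3^{h-1}}{\delta\nu}\le\frac{3^h}{\mu(A)}.$$
This proves~(\ref{eq:moment}).

A tuple $\mathbf x$ has no neighbor in $A$ exactly when $\dist(\mathbf x,A)>\eta h$. By Markov's inequality, such tuples have measure at most $(3\delta^\eta)^h/\mu(A)$. This is at most $\lambda$ when $\mu(A)\ge\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amplified}]
Choose positive rational constants $p\le26^{-1/\eta}$ and $\delta$ with $3\delta^\eta\le p^4$. Let $\gamma$ be the number defined in Lemma~\ref{lem:or}. Apply Theorem~\ref{thm:KS} with both of its parameters $\tau$ and $\gamma$ set to $\gamma^2$. Put $\alpha_1=\gamma\alpha_0\le p$. The resulting graph has an $(\alpha_1,\gamma)$-witness if the formula is satisfiable, and is a $(\gamma\alpha_1,\gamma)$-disperser otherwise. Replace every vertex of $Z$ with $\lceil1/\alpha_1\rceil$ twins. This preserves both properties and ensures that $|Z|\ge1/\alpha_1$.

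Now apply Lemma~\ref{lem:or} with $\alpha_1$ in place of $\alpha$. Since $M$ and $b$ are constants, the new graph has size $2^{O(s^\sigma)}$. Then apply Lemma~\ref{lem:and} to it. This takes time $2^{O(hs^\sigma)}$.

If the formula is satisfiable, the final graph has a set of measure at least $\alpha=p^h$ whose neighborhood has measure at most
$$2^h(13p)^{(1-\eta)h}\le(26p^{1-\eta})^h\le p^{(1-2\eta)h}=\alpha^{1-2\eta}.$$
Otherwise, it is an $(\alpha^2,\alpha^2)$-disperser, because $(3\delta^\eta)^{h/2}\le p^{2h}$.
\end{proof}

\section{$(\log n)^{1-\varepsilon}$ Hardness}\label{sec:hardness}

\begin{theorem}\label{thm:gap}
Fix $\varepsilon,\zeta\in(0,1)$ and an integer $L\ge2$. There is a deterministic algorithm that maps a SAT formula of sufficiently large size $s$, in time $2^{O(s^\zeta)}$, to a weighted graph with a conflict relation on $n$ vertices, where $s^{\zeta/2}\le n\le2^{s^\zeta}$, so that the following holds.
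\begin{itemize}
\item If the formula is satisfiable, then some partition of cost at most $(\log n)^{-(1-\varepsilon)}$ separates all conflicting pairs.
\item If the formula is unsatisfiable, then every partition of cost at most $1/2$ has a piece that contains $L$ pairwise conflicting vertices.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\eta=\varepsilon/5$ and $\sigma=\zeta\eta/2$. Apply Theorem~\ref{thm:amplified} with the least $h$ for which $\alpha=p^h\le s^{-\zeta/2}$. Then $1/\alpha=O(s^{\zeta/2})$ and $s^\sigma\le\alpha^{-\eta}$. So the resulting graph $B=(Z,X)$ satisfies
$$\log(|Z|+|X|)=O(hs^\sigma)=O(\alpha^{-\eta}\log(1/\alpha)).$$
Run the reduction from Section~\ref{sec:reduction} on $B$, $\alpha$ and $L$. We have $n\ge t\ge1/\alpha\ge s^{\zeta/2}$, and
$$\log n=t\log|X|+m\log|Z|+m\ell\log t=O\big(\alpha^{-1-\eta}\log^3(1/\alpha)\big).$$
Thus $\log n\le\alpha^{-1-2\eta}\le s^\zeta$ for large $s$. The reduction takes time polynomial in $n$, so the total running time is $2^{O(s^\zeta)}$.

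If the formula is satisfiable, Part~1 of Theorem~\ref{thm:main} gives a partition whose cost, for large $s$, is at most
$$2\alpha+2(\ell+1)\alpha^{1-2\eta}\le\alpha^{1-3\eta}\le(\log n)^{-\frac{1-3\eta}{1+2\eta}}\le(\log n)^{-(1-5\eta)}.$$
If the formula is unsatisfiable, Part~2 of Theorem~\ref{thm:main} applies.
\end{proof}

We can make the graph $G$ in this theorem simple and unweighted. Every nonzero edge weight equals $\omega$ or $t\omega$, where $\omega=2/(nt|X||Q|)$. Replace an edge of weight $i\omega$ with $i$ paths of length two, each through a new vertex. The resulting graph $G^*$ has $n^*\le n^3$ vertices, so $\log n^*=O(\log n)$. We measure cuts in $G^*$ in units of $\omega$ per edge. Every partition of $V$ extends to a partition of $G^*$ of the same cost: put each new vertex with one of its two neighbors. Conversely, restricting a partition of $G^*$ to $V$ does not increase the cost.

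\begin{proof}[Proof of Theorem~\ref{thm:multicut}]
Suppose that an algorithm approximates Multicut within $(\log n)^{1-\varepsilon}$ in time $2^{O(\log^Cn)}$, where $C\ge1$. Fix any $\zeta\in(0,1)$, and apply Theorem~\ref{thm:gap} with $\varepsilon/2$, $\zeta$ and $L=2$. Run the algorithm on $G^*$, with the conflicting pairs as demand pairs. If the formula is satisfiable, it returns a solution of cost at most
$$(\log n^*)^{1-\varepsilon}(\log n)^{-(1-\varepsilon/2)}=O\big((\log n)^{-\varepsilon/2}\big),$$
which is less than $1/2$ for large $s$. If the formula is unsatisfiable, every solution costs more than $1/2$. So we can decide SAT in time $2^{O(s^{C\zeta})}$. Since $\zeta$ is arbitrary, $\NP\subseteq\SUBEXP$.

In Correlation Clustering, the cost of a partition is the weight of the positive edges between pieces plus the weight of the negative edges inside pieces. We use the standard reduction from Multicut \citep{CGW,DEFI}. Make the edges of $G^*$ positive, with weight $\omega$, and join every conflicting pair by a negative edge of weight $1$. A partition that separates all conflicting pairs has the same cost as before, and every other partition costs at least $1$. So the same argument applies.
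\end{proof}

\begin{remark}
Under the Small Set Expansion Hypothesis, it suffices in Theorems~\ref{thm:multicut} and~\ref{thm:multi-dim} to assume that $\NP$ has no quasi-polynomial-time algorithms. Assuming the hypothesis, \citet{Man} proves that for every $\delta>0$ it is $\NP$-hard to distinguish bipartite graphs with a biclique on a $(1/2-\delta)$ fraction of each side from those with no biclique on a $\delta$ fraction of each side. The bipartite complement has a $(1/2-\delta,1/2+\delta)$-witness in the first case, and is a $(\delta,\delta)$-disperser in the second.

Given $\eta$, choose $\eta'$ and then $\delta$ so small that $p=1/2-\delta$ satisfies $(e/\eta')^{\eta'}(1/2+\delta)^{1-\eta'}\le p^{1-2\eta}$ and $3\delta^{\eta'}\le p^4$. Lemma~\ref{lem:and}, applied with $\eta'$, gives Theorem~\ref{thm:amplified} with running time $2^{O(h\log s)}$. Taking $1/\alpha=\Theta((\log s)^{1/\eta})$ in the proof of Theorem~\ref{thm:gap}, we get the same gap with $\log n=(\log s)^{O(1)}$.
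\end{remark}

\section{Hardness for $d$-Dimensional Weights}

\begin{proof}[Proof of Theorem~\ref{thm:multi-dim}]
Apply Theorem~\ref{thm:gap} with $\varepsilon/2$, an arbitrary $\zeta\in(0,1)$, and $L=\lfloor\kappa\rfloor+1$. We use the graph $G^*$ and $k=n^*$ bins. For every set $R$ of $L$ pairwise conflicting vertices, we create one resource. Every bin has one unit of this resource, every vertex of $R$ needs one unit, and the other vertices need none. There are $d\le n^L\le (n^*)^{\kappa+1}$ resources, so the instance has size polynomial in $n$. It is always feasible, since every vertex can have its own bin.

If the formula is satisfiable, take the partition from Theorem~\ref{thm:gap} and extend it to $G^*$. Every piece contains at most one vertex of each set $R$. Hence $OPT\le(\log n)^{-(1-\varepsilon/2)}$, and an algorithm with ratio $(\log n^*)^{1-\varepsilon}$ returns a partition of cost less than $1/2$ for large $s$.

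If the formula is unsatisfiable, every partition of cost at most $1/2$ puts an entire set $R$ in one bin. Its violation is then at least $L>\kappa$. So the algorithm must return a partition of cost more than $1/2$. As before, a quasi-polynomial running time implies that $\NP\subseteq\SUBEXP$.
\end{proof}

\begin{remark}\label{rem:upper}
For $n$ identical bins, the spreading metric method of \citet{ENRS} gives an almost matching upper bound. Minimize $\sum_{\{u,v\}\in E}\rho(u,v)$ over pseudometrics $\rho:V\times V\to[0,1]$ such that $\sum_vr_j(v)(1-\rho(u,v))\le c_j$ for all $u$ and $j$. This linear program is a relaxation of the problem. In any feasible solution, every ball of radius $1/2$ uses at most $2c_j$ units of resource $j$. Region growing \citep{LR,GVY} partitions $V$ into subsets of such balls while cutting $O(\log n)\,OPT$ edges.
\end{remark}

\end{document}
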